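\documentclass{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Spectral zeta functions of conformally self-similar drums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\zeta$-function of the Dirichlet Laplacian on a bounded open set is meromorphic in the whole complex plane as soon as each boundary point can be magnified by a conformal map preserving the set. This covers domains bounded by subhyperbolic Julia sets and by limit sets of convex cocompact groups, with arbitrary smooth weights and densities. The poles contributed by the boundary come from Patterson--Sullivan distributions of complex dimension. When the magnifications are M\"obius maps we prove a converse for generic densities.
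\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Connes' integral \cite{C} is read off from the first singularity of a $\zeta$-function. Carey and Sukochev \cite{CS} showed that a positive operator is measurable exactly when the residue there exists as a one-sided limit. They also showed that measurability gives no continuation beyond this point. They ended with a discussion of fractals, where the usual route to a continuation, an expansion of the heat trace in real powers of $t$, may be closed. Yet a continuation is needed for the dimension spectrum of \cite{CM} and for regularised determinants. We obtain it for a class of fractal drums which includes those bounded by the hyperbolic Julia sets and quasi-circles of \cite[Chapter IV]{C}.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set, and let $Q$ be a closed ball containing its $3$-neighbourhood. A \emph{density} is a strictly positive $\varrho\in C^\infty(Q)$. Let $\Delta_{\Omega,\varrho}$ be the self-adjoint operator in $L_2(\Omega,\varrho\,dx)$ given by the form $\int|\nabla u|^2dx$ on $H^1_0(\Omega)$. For $a\in C^\infty(Q)$ put
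$$\zeta(s;a,\varrho)=\Tr\big(a\,\Delta_{\Omega,\varrho}^{-s}\big),\qquad \Re s>d/2 .$$

If $\partial\Omega$ has upper box dimension $D<d$, then $\zeta(s;1,1)$ continues to $\Re s>D/2$, and in general no further \cite{LRZ}. More is known when the boundary is generated by similarities, because heat asymptotics then obey a renewal equation \cite{FV,FLV,vdB,HL}. An exact scaling of the spectrum also underlies the results for Laplacians on fractals in \cite{T,DGV,ST,K}. A nonlinear conformal map does not scale the spectrum. We know of no earlier continuation to $\C$ for a domain bounded by a fractal Julia set or by a quasi-Fuchsian limit set.

\begin{quest}\label{q1}
Suppose that $\partial\Omega$ is self-similar only up to conformal maps. Is $\zeta$ meromorphic in $\C$, and where can its poles lie?
\end{quest}

\begin{quest}\label{q2}
Which of the possible poles occur?
\end{quest}

A diffeomorphism $\varphi:U\to U'$ between open subsets of $\R^d$ is conformal if $D\varphi=|\varphi'|R_\varphi$ with $|\varphi'|>0$ and $R_\varphi\in O(d)$. We call it a \emph{symmetry} if also $\varphi(U\cap\Omega)=U'\cap\Omega$.

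\begin{dfn}
The set $\Omega$ is \emph{self-conformal} if for every $x\in\partial\Omega$ there is a symmetry $\varphi$, defined near $x$, with $|\varphi'(x)|>1$. Such a $\varphi$ is called a \emph{magnification}.
\end{dfn}

The next definition extends Sullivan's conformal measures \cite{S1}, as is customary for Kleinian groups \cite{BO}. Let $\pi$ be a unitary representation of $O(d)$ on a finite-dimensional space $V$, and let $z\in\C$. For a $V$-valued function $P$ write
$$\varphi^*P=|\varphi'|^z\pi(R_\varphi)^{-1}P\circ\varphi .$$

\begin{dfn}\label{dim}
The number $z$ is a \emph{complex dimension} of $\partial\Omega$ if, for some $\pi$, there is a non-zero distribution $v$ on $V$-valued test functions, supported on $\partial\Omega$, such that
\begin{equation}\label{cov}
\langle v,P\rangle=\langle v,\varphi^*P\rangle
\end{equation}
for every symmetry $\varphi:U\to U'$ and every $P\in C_c^\infty(U',V)$. The set of complex dimensions is denoted by $\mathcal D$.
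\end{dfn}

Our main result answers Question \ref{q1}.

\begin{thm}\label{main}
Let $\Omega$ be self-conformal.
\begin{enumerate}
\item[{\rm(i)}] There is a discrete set $\Sigma\subset\C$ such that, for all $a$ and $\varrho$, the function $\Gamma(s)\zeta(s;a,\varrho)$ extends meromorphically to $\C$ with poles in $\Sigma$.
\item[{\rm(ii)}] If $s_0\notin\{d/2,d/2-1,d/2-2,\dots\}$ is a pole, then $2s_0+w\in\mathcal D$ for some integer $w\ge0$. For $\varrho=1$ the only exceptional point is $d/2$.
\end{enumerate}
\end{thm}

Call $\Omega$ \emph{linearly connected} if there is a constant $C_1$ such that any $x,y\in\Omega$ are joined by a path in $\Omega$ staying within distance $C_1|x-y|$ of $x$. Quasi-discs have this property. The next theorem answers Question \ref{q2} for non-real poles, up to the integer shifts which appear in (ii).

\begin{thm}\label{converse}
Let $\Omega$ be self-conformal, linearly connected and equal to the interior of its closure. Suppose that the magnifications can be chosen to be M\"obius maps, which is automatic for $d\ge3$. Let $\Pi_\varrho$ be the set of non-real poles of $\zeta(\,\cdot\,;1,\varrho)$. Then for a dense $G_\delta$ set of densities
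$$2\Pi_\varrho+\Z=(\mathcal D\setminus\R)+\Z .$$
The same identity holds if \eqref{cov} is required only for M\"obius symmetries. If the magnifications can be chosen to be similarities, it also holds with \eqref{cov} required only for similarities.
\end{thm}

In particular, a snowflake drum of generic density has infinitely many non-real poles (Corollary \ref{koch}). From the eigenvalues of a typical quasi-Fuchsian drum one hears, modulo integers, every non-real resonance of the associated hyperbolic $3$-manifold (Corollary \ref{qf}).

The proofs use two known tools. The first is the Brownian loop measure \cite{LW,LJ}. Its relation with $\zeta$-functions appears in \cite{D,APPS,PPS}, and Brownian bridges were applied to fractal drums in \cite{BC}. The second is Ruelle's theory of transfer operators \cite{R1,R2}. We connect them through the moments of a loop. The duration of a loop does not transform by itself under a conformal map, but the duration and the moments together transform by a triangular matrix, up to an error of any prescribed order.

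\section{Proof of the main result}

A loop is a continuous map $\gamma:[0,t]\to\R^d$ with $\gamma(0)=\gamma(t)$. We use only its root $x=\gamma(0)$ and its occupation measure $\nu(h)=\int_0^th(\gamma(u))\,du$. Thus $t=\nu(1)$, and the range of $\gamma$ is the support of $\nu$. Put $\ell=\max|\gamma-x|$. If $\varphi$ is conformal near $\gamma$, then $\varphi\gamma$ denotes the loop with root $\varphi(x)$ and occupation measure $h\mapsto\nu(|\varphi'|^2h\circ\varphi)$.

Let $\mathbb P^t_{x,y}$ be the law of the Brownian bridge for the kernel $p_t(x,y)=(4\pi t)^{-d/2}e^{-|x-y|^2/4t}$. Define measures on loops by
$$\Lambda=\int_{\R^d}\int_0^\infty p_t(x,x)\,\mathbb P^t_{x,x}\,dt\,dx,\qquad \mu=t^{-1}\Lambda .$$
Since $\Lambda$ is invariant under cyclic shifts of time,
\begin{equation}\label{root}
\int F(x,\nu)\,d\Lambda=\iint F(y,\nu)\,\nu(dy)\,d\mu .
\end{equation}

Under $\mathbb P^t_{x,x}$ the variable $\ell/\sqrt t$ has a fixed law with Gaussian tails. On a set of loops where $x$ and $t$ are bounded we therefore have, for all $c,C>0$,
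\begin{equation}\label{tails}
\begin{aligned}
&\int t^{\sigma-1}\ell^N\,d\Lambda<\infty&&\text{if }\sigma>(d-N)/2,\\
&\int_{\max(t,\ell)\ge c}t^{\sigma-1}e^{C\ell}\,d\Lambda<\infty&&\text{for all }\sigma\in\R .
\end{aligned}
\end{equation}
For loops contained in a fixed bounded set, the density of $t$ decays exponentially at infinity. Hence loops which are not small will only contribute entire functions.

The following lemma is essentially known (see \cite{LW,LJ,APPS}). We need it in all dimensions, so we include the argument.

\begin{lem}\label{loops}
{\rm(a)} Let $U$ be bounded and open, let $a$ and $\varrho>0$ be continuous on $\overline U$, and let $\Re s>d/2$. Then
$$\Gamma(s)\Tr\big(a\Delta_{U,\varrho}^{-s}\big)=\int_{\gamma\subset U}a(x)\varrho(x)\,\nu(\varrho)^{s-1}d\Lambda .$$
For $a=1$ this equals $\int_{\gamma\subset U}\nu(\varrho)^s\,d\mu$.

{\rm(b)} A conformal map $\varphi:U\to U'$ carries $\mu|_{\gamma\subset U}$ to $\mu|_{\gamma\subset U'}$, when these are regarded as laws of $\nu$. Consequently, for $F\ge0$ depending on $(x,\nu)$,
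$$\int_{\gamma\subset U'}F(\gamma)\,d\Lambda=\int_{\gamma\subset U}F(\varphi\gamma)\,|\varphi'(x)|^2\,d\Lambda .$$
\end{lem}

\begin{proof}
(a) By the Feynman--Kac formula, for $\lambda\ge0$ the operator $k!(\Delta_{U,\varrho}+\lambda)^{-k-1}$ has the kernel
$$\int_0^\infty p_t(x,y)\,\mathbb E^t_{x,y}\big[\nu(\varrho)^ke^{-\lambda\nu(\varrho)};\ \gamma\subset U\big]\,dt$$
with respect to $\varrho(y)dy$. For $k>\Re s$ this kernel is bounded and continuous on $U\times U$, so traces are integrals over the diagonal. Multiply by $a$, take the trace and integrate against $\lambda^{k-s}d\lambda$. Both sides acquire the factor $\Gamma(k-s+1)$, and the formula follows. The case $a=1$ follows from \eqref{root}.

(b) By exhaustion we may assume that $U$ is bounded and that $\varphi$ is conformal near $\overline U$. Let $h>0$ be continuous on $\overline{U'}$. The Kelvin transform $u\mapsto|\varphi'|^{(d-2)/2}u\circ\varphi$ preserves the Dirichlet integral on $H^1_0$. It is also unitary from $L_2(U',h)$ to $L_2(U,|\varphi'|^2h\circ\varphi)$. By (a), the two measures give the same integral to $\nu(h)^n$ for $n>d/2$. By polarisation all their mixed moments of order $n>d/2$ agree. These moments determine the measures, because $t$ has exponential tails. The last formula follows from \eqref{root}.
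\end{proof}

From now on $\Omega$ is self-conformal. We invert finitely many magnifications and restrict them to small sets. This gives symmetries $\varphi_i:U_i\to U_i'$, $1\le i\le n$, between open subsets of $Q$, such that
$$0<\theta_0\le|\varphi_i'|\le\theta<1,\qquad\partial\Omega\subset\bigcup U_i' .$$
Fix $\chi_i\in C_c^\infty(U_i')$ with $0\le\chi_i\le1$ and $\sum\chi_i=1$ near $\partial\Omega$. Put $\chi_0=1-\sum\chi_i$. The next lemma is a standard quasi-compactness argument (compare \cite{R2}).

\begin{lem}\label{ruelle}
Let $Y=\bigoplus_{0\le w<N}Y_w$ be a finite-dimensional Hilbert space. Let $A_i(s,x)\in\operatorname{End}Y$ be smooth in $x\in U_i$ and entire in $s$. Suppose that $A_i$ maps $Y_w$ into $\bigoplus_{w'\ge w}Y_{w'}$, and that its $w$-th diagonal block is $|\varphi_i'|^{2s+w}$ times a unitary matrix independent of $s$. Put
$$\mathcal L_sP=\sum_{i=1}^nA_i(s,\cdot)\,(\chi_iP)\circ\varphi_i .$$
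For every $\sigma_0\in\R$ there is $k$ such that $(1-\mathcal L_s)^{-1}$ is a meromorphic family of bounded operators on $C^k(Q,Y)$ for $\Re s>\sigma_0$.
\end{lem}

\begin{proof}
By triangularity it suffices to treat one diagonal block. For $\Re s>\sigma_0$ the chain rule gives
$$\|\mathcal L_sP\|_{C^k}\le n\max(1,\theta_0^{2\sigma_0})\,\theta^k\|P\|_{C^k}+C(s,k)\|P\|_{C^{k-1}} .$$
Choose $k$ so that the first coefficient is at most $1/2$. For $0\le u\le1$ we obtain
$$\|P\|_{C^k}\le2\|(1-u\mathcal L_s)P\|_{C^k}+2C(s,k)\|P\|_{C^{k-1}} .$$
The embedding $C^k\subset C^{k-1}$ is compact, so $1-u\mathcal L_s$ has closed range and finite-dimensional kernel. Its index is independent of $u$. Hence $1-\mathcal L_s$ is Fredholm of index zero. For real $s\to+\infty$ we have $\|\mathcal L_s\|=O(s^k\theta^{2s})\to0$. The analytic Fredholm theorem now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
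Fix $N\ge1$. In this proof \emph{harmless} means holomorphic for $\Re s>(d-N)/2$.

\emph{Moments.} For a multi-index $\alpha\ne0$ put
$$m_\alpha(\gamma)=t^{-1}\int(y-x)^\alpha\,\nu(dy).$$
Give the variable $m_\alpha$ the weight $|\alpha|$. Let $Y_w$ be the space of polynomials in these variables which are homogeneous of weight $w$, and let $Y=\bigoplus_{w<N}Y_w$. We write $P[\gamma]$ for the value of $P\in Y$ at the moments of $\gamma$. Then $|P[\gamma]|\le C|P|\ell^w$ for $P\in Y_w$. The group $O(d)$ acts on $Y_w$ by $(\pi_w(R)P)[\gamma]=P[R^{-1}\gamma]$, and we choose an invariant inner product.

Let $\mathcal X$ be the set of loops with $x\in\Omega$, $\gamma\not\subset\Omega$ and $t\le1$. For $P\in C(Q,Y)$ and $\Re s>d/2$ define
$$\langle\mathcal U(s),P\rangle=\int_{\mathcal X}t^{s-1}P(x)[\gamma]\,d\Lambda .$$
By \eqref{tails}, this is entire in $s$ if $P$ vanishes near $\partial\Omega$.

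\emph{Reduction to $\mathcal U$.} For $\gamma\subset\Omega$, Taylor's formula gives
$$\nu(\varrho)=t\varrho(x)\Big(1+\sum_{0<|\alpha|<N}\frac{\partial^\alpha\varrho(x)}{\alpha!\,\varrho(x)}\,m_\alpha+O(\ell^N)\Big).$$
Hence
$$a(x)\varrho(x)\nu(\varrho)^{s-1}=t^{s-1}\big(P_s(x)[\gamma]+O(\ell^N)\big),$$
where $P_s\in C^\infty(Q,Y)$ is entire in $s$ and the error is locally uniform in $s$. Insert this in Lemma \ref{loops}(a). The error and the loops with $t>1$ give a harmless term. The loops in $\Omega$ with $t\le1$ are all the loops with $x\in\Omega$ and $t\le1$, less those in $\mathcal X$. By Brownian scaling,
\begin{equation}\label{reduction}
\Gamma(s)\zeta(s;a,\varrho)=\sum_{w<N}\frac{c_w(s)}{s-(d-w)/2}-\langle\mathcal U(s),P_s\rangle+\text{harmless}.
\end{equation}
The $c_w$ are entire. They vanish for odd $w$, by the symmetry of the bridge, and for all $w>0$ if $\varrho=1$.

\emph{Covariance.} Let $\varphi:U\to U'$ be a symmetry and let $K\subset U'$ be compact. For small loops rooted in $\varphi^{-1}(K)$ we have
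$$t(\varphi\gamma)=\nu(|\varphi'|^2),\qquad t(\varphi\gamma)\,m_\alpha(\varphi\gamma)=\int(\varphi(y)-\varphi(x))^\alpha|\varphi'(y)|^2\,\nu(dy).$$
Expand the integrands at $x$. Up to $O(\ell^N)$, the quotient $t(\varphi\gamma)/(|\varphi'(x)|^2t)$ is $1$ plus terms of positive weight. Similarly $m_\alpha(\varphi\gamma)$ is $|\varphi'(x)|^{|\alpha|}m_\alpha(R_\varphi(x)\gamma)$ plus terms of higher weight. Therefore, for $P\in Y$,
$$|\varphi'(x)|^2\,t(\varphi\gamma)^{s-1}P[\varphi\gamma]=t^{s-1}\big((A_\varphi(s,x)P)[\gamma]+O(|P|\ell^N)\big).$$
The matrix $A_\varphi$ is smooth in $x$, entire in $s$, and does not lower the weight. Its diagonal blocks are $|\varphi'|^{2s+w}\pi_w(R_\varphi)^{-1}$.

Since $\varphi$ is a symmetry, a small loop $\gamma$ lies in $\mathcal X$ if and only if $\varphi\gamma$ does. Lemma \ref{loops}(b) and \eqref{tails} now give, for $P$ supported in $K$,
\begin{equation}\label{covU}
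\langle\mathcal U(s),P\rangle=\langle\mathcal U(s),A_\varphi(s,\cdot)\,P\circ\varphi\rangle+\langle H_\varphi(s),P\rangle .
\end{equation}
Here $H_\varphi$ is a harmless family of functionals, bounded in the supremum norm.

\emph{Continuation.} Apply \eqref{covU} to $\varphi_i$ and $\chi_iP$, and sum over $i$. The term $\langle\mathcal U(s),\chi_0P\rangle$ is entire. So, with $A_i=A_{\varphi_i}$ and a harmless $H$,
$$\langle\mathcal U(s),(1-\mathcal L_s)P\rangle=\langle H(s),P\rangle .$$
By Lemma \ref{ruelle}, the formula
\begin{equation}\label{cont}
\langle\mathcal U(s),P\rangle=\langle H(s),(1-\mathcal L_s)^{-1}P\rangle
\end{equation}
continues $\mathcal U$ meromorphically to $\Re s>(d-N)/2$, with values in the dual of $C^k(Q,Y)$. Its poles do not depend on $a$ or $\varrho$. Since $N$ is arbitrary, \eqref{reduction} proves (i).

\emph{The poles.} Let $s_0$ be as in (ii) and take $N$ large. By \eqref{reduction}, $\mathcal U$ has a pole at $s_0$. Its leading Laurent coefficient $u$ is a non-zero distribution supported on $\partial\Omega$. By \eqref{covU},
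$$\langle u,P\rangle=\langle u,A_\varphi(s_0,\cdot)P\circ\varphi\rangle$$
for every symmetry $\varphi$. Let $w$ be the largest weight such that the restriction $v$ of $u$ to $Y_w$-valued functions is non-zero. For such functions only the diagonal block of $A_\varphi$ contributes. Thus $v$ satisfies \eqref{cov} with $\pi=\pi_w$ and $z=2s_0+w$.
\end{proof}

\begin{rem}\label{param}
Formulas \eqref{reduction} and \eqref{cont} show that the continuation depends continuously on $\varrho\in C^\infty(Q)$, locally uniformly in $s\notin\Sigma$. For $\varrho=\varrho_0+uh$ it is holomorphic in the complex parameter $u$ as long as $\Re\varrho>0$. For complex $u$ we take the integral in Lemma \ref{loops}(a) as the definition.
\end{rem}

\section{Answering Question \ref{q2}}

Let $G$ be either the M\"obius group or the group of similarities, and suppose that all $\varphi_i$ belong to $G$. Put $\mathfrak B=\R^d$ in the first case and $\mathfrak B=\{0\}$ in the second. The maps
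$$\kappa_b(y)=\frac{y+|y|^2b}{1+2b\cdot y+|b|^2|y|^2},\qquad b\in\mathfrak B,$$
satisfy $\kappa_b\kappa_{b'}=\kappa_{b+b'}$ and $R\kappa_bR^{-1}=\kappa_{Rb}$. They are the elements of $G$ which fix $0$ and have derivative $1$ there. So there are smooth $\beta_i:U_i\to\mathfrak B$ with
$$\varphi_i(x+ry)=\varphi_i(x)+r|\varphi_i'(x)|\,R_{\varphi_i}(x)\,\kappa_{r\beta_i(x)}(y).$$
Write $B_r$ for the open ball of radius $r$ about $0$. Put $O_{x,r}=(\Omega-x)/r$ and $K_i=\varphi_i^{-1}(\operatorname{supp}\chi_i)$. For $x\in K_i$ and a constant $c>0$,
\begin{equation}\label{scenery}
O_{\varphi_i(x),\,r|\varphi_i'(x)|}=R_{\varphi_i}(x)\,\kappa_{r\beta_i(x)}\,O_{x,r}\quad\text{inside }B_{c/r}.
\end{equation}

Fix integers $N\ge1$ and $m\ge0$, and a finite-dimensional unitary representation $\tau$ of $O(d)$ on $W$. For $0\le j<N$ let $\Phi_j(x,r)$ be a measurable function on $Q\times(0,1)$ whose values are symmetric $j$-linear maps $\mathfrak B^j\to W$. We call $(\Phi_j)$ a \emph{system} if
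\begin{align*}
\Phi_j(\varphi_i(x),r|\varphi_i'(x)|)&=R_{\varphi_i}(x)\cdot\!\sum_{l<N-j}\frac{r^l}{l!}\,\Phi_{j+l}(x,r)\big[\beta_i(x)^{l},\cdot\,\big]+r^{N-j}E_{ij}(x,r)
\end{align*}
for $x\in K_i$, and
$$\Phi_j(x,r)=c_j(x)+r^NE_{0j}(x,r)\qquad\text{for }x\in\operatorname{supp}\chi_0,$$
where $|c_j|\le C$ and $|\Phi_j|,|E_{ij}|\le Cr^{-m}$. The dot after $R_{\varphi_i}(x)$ is the natural action of $O(d)$ on multilinear maps.

\begin{lem}\label{systems}
For every system and every $a\in C^\infty(Q)$ the function
$$Z(s;a)=\int_Q\int_0^1a(x)\,\Phi_0(x,r)\,r^{2s-d-1}\,dr\,dx$$
is meromorphic for $\Re s>(d+m-N)/2$. Suppose that a sequence of systems with a common constant $C$ converges pointwise, together with its functions $c_j$. If each of the corresponding $Z(\cdot\,;a)$ is holomorphic at a given non-real point of this half-plane, then so is that of the limit.
\end{lem}

\begin{proof}
For $P=(P_j)$ with values in the dual spaces put
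$$\langle\mathcal Z(s),P\rangle=\sum_j\int_Q\int_0^1\langle\Phi_j(x,r),P_j(x)\rangle\,r^{2s+j-d-1}\,dr\,dx .$$
In $\langle\mathcal Z(s),\chi_iP\rangle$, $i\ge1$, substitute $(x,r)\to(\varphi_i(x),r|\varphi_i'(x)|)$. This multiplies the measure $r^{2s+j-d-1}dr\,dx$ by $|\varphi_i'|^{2s+j}$. We obtain
$$\langle\mathcal Z(s),(1-\mathcal L_s)P\rangle=\langle H(s),P\rangle,$$
where $\mathcal L_s$ is as in Lemma \ref{ruelle} and does not depend on the system. The functional $H(s)$ has three parts: integrals of the $E_{ij}$ against $r^{2s+N-d-1}$, integrals of the $\Phi_j$ over subsets of $\{r\ge\theta_0\}$, and the terms $(2s+j-d)^{-1}\int\chi_0\langle c_j,P_j\rangle\,dx$. So $H$ is meromorphic in our half-plane and has only real poles. Formula \eqref{cont}, with $\mathcal Z$ in place of $\mathcal U$, gives the continuation.

For a sequence as in the statement, the functionals $H(s)$ converge by dominated convergence. The continuations therefore converge uniformly on a small circle around the given point, and the last assertion follows from Cauchy's formula.
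\end{proof}

We need two constructions of systems.

\emph{Functions of loops.} Put $|\gamma|=\max\{|y|:y\in\gamma\}$. Let $F$ be a $W$-valued function of $\nu$ such that $b\mapsto F(\kappa_b\gamma)$ is smooth for $|b||\gamma|<1$. Write
$$D^jF(\gamma)=\partial_b^jF(\kappa_b\gamma)\big|_{b=0},\qquad\|F\|=\sum_{j\le N}\int(1+|\gamma|)^N|D^jF|\,d\mu .$$
Suppose that $\|F\|<\infty$ and that $F$ is equivariant, that is, $F(R\gamma)=\tau(R)F(\gamma)$. Then
$$\Phi_j(x,r)=\int_{\gamma\subset O_{x,r}}D^jF\,d\mu$$
is a system whose constant is $O(\|F\|)$. Indeed, loops with $|\gamma|\ge c'/r$ contribute $O(r^N\|F\|)$. For the other loops use \eqref{scenery}, Lemma \ref{loops}(b) and Taylor's formula for $b\mapsto D^jF(\kappa_b\gamma)$. The remainder is an average of $O(r^{N-j})|D^NF(\kappa_b\gamma)|$ along a segment. By Lemma \ref{loops}(b) its $\mu$-integral is $O(r^{N-j}\|F\|)$.

\emph{Functions of sets.} Put $L=8C_1+6$. Take $\varepsilon>0$ so small that $\kappa_b$ is $2$-bi-Lipschitz on $B_{4L}$ for $|b|\le2\varepsilon$. Let $\eta$ be a smooth radial probability density on $\mathfrak B$ supported in $|b|<\varepsilon$. (If $\mathfrak B=\{0\}$, integration against $\eta$ means evaluation at $0$.) Let $\mathcal C$ be the family of sets $R\kappa_bO_{x,r}$ with $R\in O(d)$, $|b|\le2\varepsilon$, $x\in Q$ and $0<r<1$.

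Let $\Psi(O)$ be a $W$-valued function of $O\cap B_L$, measurable with respect to the events $\{K\subset O\}$ with $K$ compact. Put
\begin{equation}\label{sharp}
\Psi^\sharp(O)=\int_{O(d)}\int_{\mathfrak B}\eta(b)\,\tau(R)^{-1}\Psi(R\kappa_bO)\,db\,dR .
\end{equation}
If $|\Psi|\le Cr^{-m}$ on $\mathcal C$, then
$$\Phi_j(x,r)=\partial_b^j\Psi^\sharp(\kappa_bO_{x,r})\big|_{b=0}$$
is a system. This follows from \eqref{scenery} and Taylor's formula, because all derivatives fall on $\eta$.

Formula \eqref{sharp} also defines $F^\sharp$ for a function $F$ of loops. For $F$ supported on loops in $B_L$ put $\Psi_F(O)=\int_{\gamma\subset O}F\,d\mu$. By Lemma \ref{loops}(b),
\begin{equation}\label{match}
(\Psi_F)^\sharp(O)=\int_{\gamma\subset O}F^\sharp\,d\mu .
\end{equation}

\begin{prop}\label{audible}
Let $\Omega$ be as in Theorem \ref{converse}, and let $z\notin\R$. Suppose that a distribution $v\ne0$ on $\partial\Omega$ satisfies \eqref{cov} for all symmetries belonging to $G$. Then for some density $\varrho$ the function $\zeta(\,\cdot\,;1,\varrho)$ has a pole in $(z+\Z)/2$.
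\end{prop}

\begin{proof}
Assume that there is no such density. Let $W=V^*$ with the contragredient representation. Take $m$ at least $|\Re z|$ plus the order of $v$, and take $N>d+m-\Re z$. Call a system \emph{regular} if $Z(\cdot\,;a)$ is holomorphic at $z/2$ for every polynomial $a$. We use the same word for the function $F$ or $\Psi$ which defines the system. We show that larger and larger classes of systems are regular, and then use $v$ to build one which is not.

\emph{Step 1.} Put $M_\alpha=t^{-1}\nu(y^\alpha)$. For a polynomial $p$ in these variables let
$$I_p(s)=\int_{\gamma\subset\Omega}t^s\,p(M)\,d\mu .$$
We claim that $I_p$ is meromorphic and has no pole in $(z+\Z)/2$. Let $h$ be a real polynomial and let $\varrho=1+uh$. By Lemma \ref{loops}(a),
$$\partial_u^k\big|_{u=0}\,\Gamma(s)\zeta(s;1,\varrho)=s(s-1)\cdots(s-k+1)\int_{\gamma\subset\Omega}t^s\,(\nu(h)/t)^k\,d\mu .$$
By Remark \ref{param} and our assumption, the left side has no pole in $(z+\Z)/2$. The factor in front of the integral does not vanish there. Powers of linear forms span all polynomials, so the claim follows.

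\emph{Step 2.} Let $\bar x=t^{-1}\nu(y)$ be the barycentre of $\gamma$. Let $\mathcal A$ be the span of the functions $\psi(t)\omega(\bar x)p(M)$, where $\psi\in C_c^\infty(0,\infty)$, $\omega\in C_c^\infty(\R^d)$ is radial and $p$ is a $W$-valued polynomial. We claim that every equivariant $F\in\mathcal A$ is regular. By Lemma \ref{loops}(b),
$$Z(s;a)=\int_{\gamma\subset\Omega}\int_Q\int_0^1a(x)\,F\Big(\frac{\gamma-x}r\Big)\,r^{2s-d-1}\,dr\,dx\,d\mu ,$$
where $x$ is now the variable of integration. For small $t$ the conditions $r<1$ and $x\in Q$ hold automatically on the support of the integrand. Substitute $x=\bar x-ry$ and $r=u\sqrt t$. The inner integral becomes a finite sum of terms $e(s)\,t^{s+k/2}p'(M)$, with $e$ entire, $k\in\Z$ and $p'$ a polynomial. Up to an entire function, $Z(s;a)$ is therefore a finite sum of terms $e(s)I_{p'}(s+k/2)$. Step 1 gives the claim.

\emph{Step 3.} Let $F_0$ be a bounded Borel function of $\nu$, supported on loops in $B_L$ with $1\le t\le2$. We claim that $\Psi_{F_0}$ is regular. By \eqref{match} and Lemma \ref{systems}, it suffices to approximate $F_0^\sharp$ in norm by equivariant elements of $\mathcal A$. Averaging over $O(d)$ is bounded and preserves $\mathcal A$. So it is enough to show, for each scalar component, that $F_0^\flat$ lies in the closure $\overline{\mathcal A}$, where
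$$F^\flat(\gamma)=\int\eta(b)F(\kappa_b\gamma)\,db .$$
Fix $\psi$ and $\omega$ with $\psi(t)\omega(\bar x)=1$ on the support of $F_0^\flat$. On the support of $\psi\omega$ every function $e^{C|\gamma|}$ is $\mu$-integrable.

Let $h$ be smooth and bounded, with bounded derivatives. It is a limit of polynomials in the norm $\max_{|\alpha|\le N}\sup e^{-|y|}|\partial^\alpha h|$, by the classical weighted approximation theorem. The derivatives $D^j$ of $\nu(h)$ are obtained by applying to $h$ differential operators of order at most $j$ with polynomial coefficients. Hence $\psi\omega\,\nu(h_1)\cdots\nu(h_k)\in\overline{\mathcal A}$ for all such $h_i$.

If $h\in C_c^\infty(\R^d)$, the functions $|\kappa_b'|^2h\circ\kappa_b$ are of this kind, uniformly for $|b|\le\varepsilon$. Passing to the limit in Riemann sums, we get $\psi\omega F^\flat\in\overline{\mathcal A}$ for $F=\nu(h_1)\cdots\nu(h_k)$ with $h_i\in C_c^\infty(\R^d)$.

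The occupation measures of all the loops $\kappa_b\gamma$ that occur lie in a set $\{\nu:\nu((1+|y|^2)^{-2})\le C\}$. On this set the products above are bounded and generate the Borel $\sigma$-algebra. The class of bounded $F$ with $\psi\omega F^\flat\in\overline{\mathcal A}$ is closed under bounded pointwise limits, because the derivatives of $F^\flat$ fall on $\eta$. By the monotone class theorem it contains $F_0$, which proves the claim. Finally $|\Psi_F|\le\|F\|_{L_1(\mu)}$, so the claim extends from bounded to integrable $F_0$.

\emph{Step 4.} We show that every bounded measurable function of $O\cap B_1$ is regular. The argument is that of Choquet's uniqueness theorem for random sets. Let $\mathcal V$ be the space of bounded scalar $\Psi$ such that $\Psi e$ is regular for all $e\in W$. It contains the constants. By Lemma \ref{systems} it is closed under bounded pointwise convergence on $\mathcal C$.

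Let $S\subset B_{L-1}$ be compact and connected, let $0<\delta<1/2$, and let $k\ge3$. Consider the loops with $1\le t\le2$ whose range is at Hausdorff distance less than $1/k$ from the closed $\delta$-neighbourhood of $S$. They form a set of positive finite measure. Let $F_{k,\delta}$ be its normalised indicator.

Every $O\in\mathcal C$ coincides in $B_L$ with the interior of its closure. Therefore, as $k\to\infty$, $\Psi_{F_{k,\delta}}(O)$ tends to $1$ if $\delta<\operatorname{dist}(S,O^c)$ and to $0$ if $\delta>\operatorname{dist}(S,O^c)$. Average $F_{k,\delta}$ over $0<\delta<\delta_0$, let $k\to\infty$, and then let $\delta_0\to0$. By Step 3 the indicator of $\{S\subset O\}$ belongs to $\mathcal V$.

Now let $K\subset B_1$ be a non-empty finite union of closed balls with rational centres and radii. Let $\mathcal S$ be the family of connected subsets of $B_{L-1}$ obtained by adding to $K$ finitely many segments with rational endpoints. It is countable and closed under finite unions. By linear connectedness and the choice of $L$, any two points of $O\cap B_1$ are joined in $O\cap B_{L-1}$, for every $O\in\mathcal C$. So on $\mathcal C$
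$$\{K\subset O\}=\bigcup_{S\in\mathcal S}\{S\subset O\}.$$
By inclusion--exclusion and a monotone limit, the indicator of $\{K\subset O\}$ belongs to $\mathcal V$. These events form a countable family, closed under intersection, which determines $O\cap B_1$. Hence $\mathcal V$ contains every bounded function measurable with respect to them.

\emph{Step 5.} Fix a radial $\xi\in C_c^\infty(B_1)$ with $\int\xi=1$. Each $O\in\mathcal C$ has the form $g\Omega$ with $g(y)=R\kappa_b((y-x)/r)$. Define $\Psi_v(O)\in V^*$ by
$$\Psi_v(O)(e)=\langle v,g^*(\xi e)\rangle,\qquad e\in V .$$
If $g\Omega\cap B_1=\tilde g\Omega\cap B_1$, then $\tilde g^{-1}g:g^{-1}B_1\to\tilde g^{-1}B_1$ is a symmetry belonging to $G$. By \eqref{cov}, $\Psi_v(O)$ depends only on $O\cap B_1$. It is continuous in $(R,b,x,r)$, so by Lusin's separation theorem it is a measurable function of the countably many events in Step 4. Moreover $|\Psi_v|\le Cr^{-m}$. Its truncations are regular by Step 4, and so $\Psi_v$ is regular by Lemma \ref{systems}.

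On the other hand,
$$\Psi_v^\sharp(O_{x,r})(e)=r^{-z}\Big\langle v,\ \tilde\xi\Big(\frac{\cdot-x}r\Big)e\Big\rangle,\qquad\tilde\xi e=\int\eta(b)\,\kappa_b^*(\xi e)\,db .$$
We may assume that $\varepsilon$ was chosen so small that the matrix $\int\tilde\xi$ is invertible. For a polynomial $a$,
$$Z(s;a)(e)=\int_0^1r^{2s-z-1}\Big\langle v,\int a(\cdot-ry)\,\tilde\xi(y)e\,dy\Big\rangle\,dr .$$
The bracket is a polynomial in $r$. So the residue at $s=z/2$ is $\frac12\langle v,a\,(\int\tilde\xi)e\rangle$. Since $v\ne0$ has compact support, this residue is non-zero for some $a$ and $e$. Thus $\Psi_v$ is not regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $s_0\in\Sigma$ be a pole for some density. By Remark \ref{param}, the Laurent coefficients at $s_0$ are continuous in $\varrho$ and analytic along segments. The set of densities is convex, so $s_0$ is a pole for an open dense set of densities. Intersect these countably many sets.

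Let $\mathcal D_G\supset\mathcal D$ be defined by requiring \eqref{cov} only for symmetries in $G$. For $\varrho$ in the intersection, Theorem \ref{main}(ii) and Proposition \ref{audible} give
$$2\Pi_\varrho+\Z\subset(\mathcal D\setminus\R)+\Z\subset(\mathcal D_G\setminus\R)+\Z\subset2\Pi_\varrho+\Z .\qedhere$$
\end{proof}

\section{Julia sets, limit sets and the snowflake}

\subsection{Examples}

\begin{prop}\label{examples}
The following sets are self-conformal.
\begin{enumerate}
\item[{\rm(a)}] A bounded, completely invariant union of Fatou components of a subhyperbolic rational map $f$.
\item[{\rm(b)}] A bounded open set invariant under a convex cocompact group of M\"obius maps of $\R^d$, whose boundary is the limit set.
\item[{\rm(c)}] An open ball with such a Julia set or limit set, contained in the ball, removed.
\item[{\rm(d)}] The von Koch snowflake.
\end{enumerate}
\end{prop}

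\begin{proof}
(a) The boundary is the Julia set $J$. The map $f$ uniformly expands on $J$ an orbifold metric, whose finitely many singular points on $J$ are postcritical and land on repelling cycles \cite[\S19]{M}.

Suppose first that $f^j(x)=p$ is a repelling periodic point with multiplier $\lambda$, and let $q$ be the local degree of $f^j$ at $x$. Choose coordinates in which $f^j$ is $u\mapsto u^q$ near $x$ and the return map is linear near $p$. Then $u\mapsto\lambda^{1/q}u$ is a magnification at $x$.

Otherwise the orbit of $x$ contains no critical or singular point. Since cycles in $J$ repel, the orbit is infinitely often at a definite distance from the singular points. Along these times $|(f^j)'(x)|\to\infty$, so an iterate of $f$ is a magnification.

(b) Every limit point is conical, and hence is magnified by an element of the group \cite{S2}.

(c) The same maps apply. Points of the outer sphere are magnified by M\"obius automorphisms of the ball.

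(d) The boundary consists of twelve copies of one side, scaled by $1/3$. At an interior point of a copy, use the similarity which maps that copy onto a side. At each of the twelve junctions, use the dilation by $3$ centred there.
\end{proof}

\subsection{Results}

Let $f$ be a hyperbolic rational map with Julia set $J\subset\C$ of dimension $\delta$. For integers $j,k\ge0$ and large $\Re s$ put
$$Z_{j,k}(s)=\exp\Big(-\sum_{n\ge1}\frac1n\sum_{x\in J,\ f^n(x)=x}\frac{|\lambda|^{-2s}\lambda^{-j}\bar\lambda^{-k}}{|1-\lambda^{-1}|^2}\Big),\qquad\lambda=(f^n)'(x).$$
By Ruelle's theorems \cite{R1,R2}, $Z_{j,k}$ is entire. It vanishes at $s$ whenever a non-zero distribution on $J$ is fixed by the dual of the operator
$$h\mapsto\sum_\varphi|\varphi'|^{2s}\varphi'^{\,j}\,\overline{\varphi'}^{\,k}\,h\circ\varphi ,$$
where $\varphi$ runs over the inverse branches of $f$.

\begin{cor}\label{julia}
Let $\Omega\ne\emptyset$ be as in Proposition \ref{examples}(a), with $f$ hyperbolic.
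\begin{enumerate}
\item[{\rm(i)}] Every pole $s\ne1$ of $\Gamma(s)\zeta(s;a,1)$ is a zero of some $Z_{j,k}$.
\item[{\rm(ii)}] The only possible pole in $\Re s>\delta/2$ is $s=1$. There is $c>0$ such that for all $a$
$$\lim_{s\to\delta/2}(s-\delta/2)\,\zeta(s;a,1)=-c\int_Ja\,d\mathcal H^\delta .$$
\end{enumerate}
\end{cor}

\begin{proof}
(i) Under $SO(2)$ the representation $\pi_w$ splits into characters $e^{i(j-k)\vartheta}$ with $j+k=w$. Take a non-zero component of the distribution found in the proof of Theorem \ref{main}. It satisfies \eqref{cov} with the weight $|\varphi'|^{2s}\varphi'^{\,j}\overline{\varphi'}^{\,k}$ for every inverse branch $\varphi$. A partition of unity shows that it is fixed by the dual of the operator above.

(ii) The set $J$ is Ahlfors $\delta$-regular, $\delta<2$, and every $\delta$-conformal measure is a multiple of $\mathcal H^\delta|_J$ \cite{S1}. Both $\Omega$ and its exterior are non-empty and completely invariant, so both accumulate at every point of $J$. By compactness and bounded distortion, each disc of radius $r\le1$ centred on $J$ contains discs of radius comparable to $r$ lying in each of them. Together with the Gaussian tails of the bridge this gives
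$$\frac1{4\pi t}\int_\Omega\mathbb P^t_{x,x}(\gamma\not\subset\Omega)\,dx\asymp t^{-\delta/2},\qquad0<t\le1 .$$
In the same way, the weight $w$ component of $\mathcal U$ converges for $\Re s>(\delta-w)/2$. The weight $0$ component therefore has a simple pole at $\delta/2$, and its residue is a non-zero positive measure on $J$. By \eqref{covU} this measure is $\delta$-conformal. Now apply \eqref{reduction}.
\end{proof}

\begin{cor}\label{koch}
Let $\Omega$ be the von Koch snowflake and let $D=\log4/\log3$. There is an integer $q\ge1$ with the following property. For a generic density $\varrho$ and every integer $n\ne0$, the function $\zeta(s;1,\varrho)$ has a pole with $2s\in D+2\pi iqn/\log3+\Z$. In particular, the heat trace has no complete asymptotic expansion in real powers of $t$ and $\log t$.
\end{cor}

\begin{proof}
Let $\mathsf K$ be one side of the snowflake. Let $T\subset\R/(\log3)\Z$ consist of the logarithms of the ratios of the similarities which map $\mathsf K$ into $\partial\Omega$. Composing such maps, after passing to subarcs, shows that $T$ is a semigroup. Small arcs can be magnified by $3$, so every element of $T$ is realised by a copy of diameter bounded below. Hence $T$ is closed.

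Call a point of a planar set a tip if, near that point, the set lies in a sector of angle less than $\pi$ with vertex there. A planar set has at most countably many tips. The arc $\mathsf K$ has at least two interior tips, and they are mapped to tips of $\partial\Omega$. So $T$ is countable.

A countable closed subsemigroup of the circle is a finite group. Let $q$ be its order. Every similarity which is a symmetry near a boundary point then has ratio in $3^{\Z/q}$. Therefore $\mathcal H^D|_{\partial\Omega}$ satisfies \eqref{cov} for similarities with $z=D+2\pi iqn/\log3$, and Theorem \ref{converse} applies. An expansion of the stated kind would allow only real singularities.
\end{proof}

Let $\mathcal K$ be a torsion-free convex cocompact Kleinian group. Each non-real resonance $z$ of $\mathcal K\backslash\mathbb H^3$ gives a non-zero scalar distribution on the limit set which satisfies \eqref{cov} for all $\varphi\in\mathcal K$ \cite{BO}. If $\mathcal K$ is non-elementary, some vertical strip contains infinitely many resonances \cite{GN}.

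\begin{cor}\label{qf}
Let $\Omega\subset\C$ be a bounded quasi-disc, not a round disc, whose stabiliser $\mathcal K$ in the full M\"obius group is a quasi-Fuchsian closed surface group. For a generic density $\varrho$, every non-real resonance of $\mathcal K\backslash\mathbb H^3$ lies in $2\Pi_\varrho+\Z$. In particular $\Pi_\varrho$ is infinite.
\end{cor}

\begin{proof}
By Theorem \ref{converse} it suffices to show that a M\"obius symmetry $\varphi:U\to U'$ with $U\cap\partial\Omega\ne\emptyset$ belongs to $\mathcal K$.

Choose a loxodromic $g\in\mathcal K$ with attracting fixed point $p\in U$ and repelling fixed point $p'$. The limit point $\varphi(p)$ is conical. So there are $g_n\in\mathcal K$ such that $h_n=g^{-n}\varphi^{-1}g_n$ converges, along a subsequence, to a M\"obius map $h$. The set $h_n\Omega$ agrees with $\Omega$ on $g^{-n}U$, and these sets exhaust the complement of $p'$. Hence $h\in\mathcal K$, and after changing $g_n$ we may assume that $h=1$.

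Suppose that $h_n\ne1$ for all $n$. Then powers of $h_n$ converge, along a subsequence, to a non-trivial one-parameter group which locally preserves $\partial\Omega\setminus\{p'\}$. So $\partial\Omega$ contains a smooth arc, and is therefore a circle \cite{Bo}. This is excluded. Thus $h_n=1$ for some $n$, which means that $\varphi\in\mathcal K$.
\end{proof}

\subsection{Discussion}

Theorem \ref{main} places every self-conformal drum at the top of the hierarchy of conditions discussed in \cite{CS}. Its $\zeta$-functions, with all smooth weights, have a common discrete set of singularities in $\C$. The proof does not pass through an expansion of the heat trace, and we do not derive one. That would require bounds on $(1-\mathcal L_s)^{-1}$ in vertical strips.

Theorem \ref{converse} has three limitations. First, it concerns generic densities and says nothing about which residues vanish for $\varrho=1$. Second, it locates $2s$ only modulo integers. In particular, we do not decide whether the leading periodic function in the heat asymptotics of the snowflake \cite{FLV} is non-constant. Third, it does not cover Julia sets. The averaging in \eqref{sharp} uses the finite dimension of the M\"obius group, whereas the distortions of a rational map form an infinite-dimensional family. It remains open which zeros of the functions $Z_{j,k}$, other than $\delta/2$, are poles.

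\end{document}
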